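# Spherical Classes in the Homology of the Symmetric Groups

Claude

*Autonomous unpublished manuscript*

The Nishida relations, which Bisson and Joyal [1] express by means of formal power series, govern the action of the Steenrod algebra on $H_*\Sigma_\infty=H_*Q_0S^0$. The classical question behind them is which of these homology classes are spherical. Here we answer it for integral homology, away from the prime 2. For $p$ odd and $d>0$, the $p$-primary image of the Hurewicz map
$$\pi_d^s\longrightarrow H_d(Q_0S^0;\mathbf Z)$$
is generated by $\alpha_1$, by the elements of Kervaire invariant one, and by one further class when $p=3$ and $d=11$ (Theorem 3). For $p\ge5$ this leaves only $\alpha_1$ and $\beta_1$. On the way we prove the odd-primary form of the Curtis conjecture [6], which goes back to Wellington [23] (Theorem 2).

The mod 2 conjecture is proved in a recent preprint of OpenAI [21]. The plan of Sections 2 and 5 (last nonzero suspension, mapping cone, Cartier descent) appears there for $p=2$, but we use none of its results. At odd primes, Kuhn [16] related the Hurewicz map to Adams filtration, and Chơn and Như [3] treated its algebraic approximation through filtration three. We do not determine the 2-primary integral image.

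## 1. The Nishida relations and differential forms.

Throughout, $p$ is an odd prime, spaces are localized at $p$, and coefficients are $\mathbf F_p$ unless shown. Let $X_m$ be the base component of $QS^m$ for $m\ge0$, and put $X_{-1}=\Omega X_0$. We write $\sigma$ for the homology suspension, $h$ and $h_{\mathbf Z}$ for the mod $p$ and integral Hurewicz maps, and Prim and Ind for primitives and indecomposables.

Recall from [19] that in a connected bicommutative Hopf algebra the map $\mathrm{Prim}\to\mathrm{Ind}$ is bijective in odd degrees. Its kernel consists of $p$-th powers, and so lies in degrees divisible by $2p$. If the algebra is free commutative, the even primitives lie in a polynomial sub-Hopf algebra, and every decomposable primitive is the $p$-th power of a primitive.

Let $x_m$ be the fundamental class of $S^m$; for $m=0$ it is the class of $B\Sigma_1\subset\coprod B\Sigma_k$. Let $R(r,m)$ be the span of the words $\beta^{\epsilon_1}Q^{i_1}\cdots\beta^{\epsilon_r}Q^{i_r}x_m$. These have *weight* $p^r$, and the Adem relations preserve the number of Bocksteins in a word. We use the following facts (see part I of [5]).

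1) For $m\ge0$, the algebra $H_*X_m$ is free commutative on the nonzero admissible words of positive degree which are not $p$-th powers. For $m\ge1$ we have $\mathrm{Prim}\,H_*X_m=\bigoplus_rR(r,m)$. For $m=0$ we regard $H_*X_0$ as $H_*(\coprod B\Sigma_k)/(x_0-1)$; this respects the $Q^i$ modulo decomposables.

2) For $m\ge0$, the map $\sigma:\mathrm{Ind}\,H_*X_m\to\mathrm{Prim}\,H_*X_{m+1}$ is bijective from odd to even degrees. Its kernel consists of the classes $\beta Q^nx$ with $|x|=2n-1$, and these are nonzero when $x$ is.

3) In any infinite loop space, the Nishida relations give
$$P^1_*\beta Q^nx=\pm(\beta x)^p\qquad\text{for }|x|=2n-1.\tag{1}$$

We identify $H^*B(\mathbf Z/p)^r$ with the algebra of polynomial differential forms in $y_1,\dots,y_r$, where $|y_s|=2$ and $|dy_s|=1$. Put $e_j=\sum_s y_s^{p^j}\partial/\partial y_s$. For $j\ge1$ this is the action on coefficients of the Milnor operation dual to $\xi_j$, which we also call $e_j$. The odd Milnor primitive $q_j$, where $q_0=\beta$, acts by contraction with $e_j$.

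The Dickson algebra is $D=\mathbf F_p[c_0,\dots,c_{r-1}]$, where $\sum_{i\le r}c_iT^{p^i}$ is the monic polynomial whose roots are the linear forms in the $y_s$. Put $a_i=c_i/c_0$ for $1\le i\le r$. From the identities $\sum_i c_iy_s^{p^i}=0$ and their derivatives we obtain
$$e_jc_i=-\delta_{ij}c_0\quad(0\le i,j<r),\qquad e_ja_i=-\delta_{ij}\quad(1\le i,j\le r),\qquad e_0=-\sum_{i=1}^ra_ie_i.\tag{2}$$

For $r\ge1$ let $N(r,m)$ be the span of the monomials
$$c_0^ac_1^{b_1}\cdots c_{r-1}^{b_{r-1}}\,dc_S,\qquad a\in\mathbf Z,\quad b_i\ge0,\quad S\subset\{0,\dots,r-1\},\quad 2a+|S|\ge m,$$
where $dc_S=\prod_{i\in S}dc_i$. These are polynomial forms. The Nishida relations are summarized by an isomorphism of Steenrod modules
$$R(r,m)^*\simeq\Sigma^mN(r,m).$$
Under it, words with $k$ Bocksteins are dual to $k$-forms, and $\sigma$ is dual to the inclusion $N(r,m+1)\subset N(r,m)$. See [20], and Sections 2 and 4 of [3]; up to sign, $dc_i$ is Mùi's invariant $R_{r;i}$.

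**Definition:** A class is *full* if it is a combination of words in which every letter carries a Bockstein. The empty word $x_m$ is full.

**Proposition 1.** *Let $m\ge0$. A class of odd degree in $\mathrm{Ind}\,H_*X_m$ which is annihilated by all the $q_j$ is full.*

*Proof.* The $p$-th powers in $R(r,m)$ are killed by $\sigma$ and have degree divisible by $2p$. A monomial with $2a+|S|>m$ therefore vanishes on them. So does a monomial with $2a+|S|=m$ and $0\in S$, since its degree in $\Sigma^mN(r,m)$ is $-2$ modulo $2p$. Thus every monomial of $N(r,m)$ containing $dc_0$ is a functional on Ind.

Let $u$ be a monomial of odd degree in $\Sigma^mN(r,m)$ with $|S|<r$. By parity $2a+|S|\ge m+1$. Let $i$ be the least index outside $S$. Then $u'=c_0^{-1}dc_i\wedge u$ lies in $N(r,m)$ and contains $dc_0$, and $q_iu'=-u$ by (2). So the class vanishes on $u$. ∎

## 2. Extensions and the Cartier operator.

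Let $\mathcal P$ be the algebra of reduced powers. Give both $y_s$ and $dy_s$ *grade* one, so that $P^i$ raises grade by $i(p-1)$. For $r\ge1$ and $r+2\delta\ge1$, the $r$-forms in $N(r,r+2\delta)$ make up the $\mathcal P$-module
$$M_\delta=c_0^\delta\,D\,dc_0\cdots dc_{r-1}.$$

For $\mathbf i\in\mathbf Z^r$ put
$$[\mathbf i]=a_1^{i_1}\cdots a_r^{i_r}\,d\log a_1\cdots d\log a_r,\qquad\rho(\mathbf i)=-\delta-\sum_l i_l.$$
Since $dc_0\cdots dc_{r-1}=\pm a_r^{-r-1}da_1\cdots da_r$, a basis of $M_\delta$ is given by the $[\mathbf i]$ with $i_1,\dots,i_{r-1}\ge1$ and $\rho(\mathbf i)\ge1$. Writing $\mathbf 1_j$ for the unit vectors, we have
$$\operatorname{grade}[\mathbf i]+\delta=-\rho(\mathbf i)-\sum_lp^li_l,\qquad e_j[\mathbf i+\mathbf 1_j]=-i_j[\mathbf i]\quad(1\le j\le r).\tag{3}$$
In particular,

$(*)$ a basis element $[\mathbf i]$ with $\rho(\mathbf i)\ge2$ and $p\nmid i_l$ lies in $e_lM_\delta$.

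Recall that the Cartier operator $\mathcal C$ sends $[\mathbf i]$ to $[\mathbf i/p]$ if $p$ divides $\mathbf i$, and to zero otherwise. It is independent of coordinates, so the same formula holds in the $y_s$, where it is known as the Kameko map. In those coordinates Lucas's theorem gives $\mathcal C\theta=\phi(\theta)\mathcal C$ for $\theta\in\mathcal P$. Here $\phi:\mathcal P\to\mathcal P$ is the homomorphism sending $P^i$ to $P^{i/p}$, or to zero if $p\nmid i$.

The operations $e_j$, $j\ge1$, commute and satisfy $e_j^p=0$, and $\ker\phi=\sum_je_j\mathcal P$. If $p\mid\delta$, then $\mathcal C$ maps $M_\delta$ onto $M_{\delta/p}$.

**Definition:** An *extension of type* $(n,\delta)$, with $n\ge1$, is an exact sequence of graded $\mathcal P$-modules
$$0\to\mathbf F_p\tau\to L\to M_\delta\to0$$
with $\tau$ of grade $pn-\delta$. Elements of lower grade lift uniquely to $L$, and we use the same symbols for their lifts. The *functional* of $L$ is defined in grade $n-\delta$ by $P^nu=w(u)\tau$.

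**Proposition 2.** *If $p$ divides $n$ and $\delta$, then every extension of type $(n,\delta)$ is the pullback, along $\mathcal C$ and $\phi$, of an extension of type $(n/p,\delta/p)$.*

*Proof.* Let $L'$ be the part of $L/\sum_je_jL$ in grades divisible by $p$. It is a direct summand, and $\mathcal P$ acts on it through $\phi$. In these grades every basis element has $\rho\ge p$ by (3). By $(*)$, $\mathcal C$ identifies the corresponding part of $M_\delta/\sum_je_jM_\delta$ with $M_{\delta/p}$. So it suffices to show that $\tau\notin\sum_je_jL$.

Suppose that $\tau=\sum_je_ju_j$. The basis elements occurring in $u_j$ have $\rho\equiv-1$ and $\sum_l i_l\equiv1$ modulo $p$. Since $p-1\ge2$, they lie in $\sum_{l\le r}e_lM_\delta$ by $(*)$. As the $e_j$ commute, we may therefore assume that $u_j=0$ for $j>r$.

Now collect terms. By (3), $\tau$ is a sum of expressions
$$\sum_{j\le r}\lambda_j\,e_j[\mathbf i+\mathbf 1_j],\qquad\text{with }\sum_j\lambda_ji_j=0\text{ in }\mathbf F_p,$$
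where $[\mathbf i]$ has grade $pn-\delta$ and $\rho(\mathbf i)$ is a positive multiple of $p$. We show that each of them vanishes in $L$.

Suppose first that $p\nmid i_l$ for some $l$. For $j\ne l$ with $\lambda_j\ne0$, the element $U=[\mathbf i+\mathbf 1_j+\mathbf 1_l]$ lies in $M_\delta$, because $\rho(\mathbf i)\ge3$. The relation $e_je_lU=e_le_jU$ in $L$ reads
$$e_j[\mathbf i+\mathbf 1_j]=(i_j/i_l)\,e_l[\mathbf i+\mathbf 1_l],$$
where the right side means zero if $i_j=0$. So the expression vanishes.

Suppose next that $p$ divides $\mathbf i$. Since $p\mid n$, formula (3) shows that $p^2$ divides $\rho(\mathbf i)$. Hence $[\mathbf i+p\mathbf 1_j]$ lies in $M_\delta$ whenever $\lambda_j\ne0$, and $[\mathbf i+\mathbf 1_j]$ is a nonzero multiple of $e_j^{p-1}[\mathbf i+p\mathbf 1_j]$. Each term vanishes, since $e_j^p=0$. ∎

**Example:** For $r=1$, the module $M_0$ has basis $u_i=y^{(p-1)i}d\log y$, $i\ge1$, with $P^1u_{i-1}=-iu_i$. An extension of type $(p-1,0)$ therefore splits exactly when $P^{p-1}u_1=0$ in it. By Proposition 2, an extension of type $((p-1)p^j,0)$ splits exactly when its functional is zero.

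**Theorem 1.** *Suppose that the functional of an extension of type $(n,\delta)$ is nonzero and vanishes on the image of $P^i$ for all $i>0$. Then $r=1$, $\delta=0$, and $n=(p-1)p^j$ for some $j\ge0$.*

*Proof.* Suppose that $p\mid n$. The basis elements of grade $n-\delta$ have $\rho$ divisible by $p$. By $(*)$, the functional can be nonzero on $[\mathbf i]$ only if $p$ divides $\mathbf i$, and then $p\mid\delta$. Proposition 2 gives an extension of type $(n/p,\delta/p)$ which satisfies the same hypotheses. So we may assume that $p\nmid n$.

Then $P^n=n^{-1}P^1P^{n-1}$. A form of grade $n-\delta$ has a coefficient of polynomial degree $n-\delta-r$, and is killed by $P^{n-1}$ if $r+\delta\ge2$. Hence $r+\delta\le1$. Together with $r+2\delta\ge1$ this forces $r=1$ and $\delta=0$. Finally $n=(p-1)i$ with $p\nmid i$, and $u_i$ is in the image of $P^1$ unless $i=1$. ∎

## 3. Pure classes and complex cobordism.

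Put $H=H_*X_0$. Let $B\subset H$ be the subalgebra generated by the words without Bocksteins, and $I$ the ideal generated by the other words. By the diagonal Cartan formula, $B$ is a sub-Hopf algebra and $I$ is a Hopf ideal. We have $H=B\oplus I$, and $I$ contains $\beta H$ and all classes of odd degree.

Let $V:H\to H$ be dual to the $p$-th power. It divides the indices of a word by $p$ if they are all divisible and there is no Bockstein, and it kills the other words. Thus $V(H)=V(B)=B$.

**Definition:** A class in $H^*X_0$ is *pure* if it vanishes on $I$.

The pure classes form a subring. It is complementary to the ideal of classes vanishing on $B$, which are exactly the classes with $v^p=0$, and also exactly the nilpotent classes. By Borel's theorem, $H^*X_0$ is a tensor product of an exterior algebra, a polynomial algebra, and algebras $\mathbf F_p[v_k]/(v_k^p)$.

The primitive cohomology classes form the Steenrod submodule $(\mathrm{Ind}\,H)^*$ of $\bigoplus_rN(r,0)$. It is graded by the degree of forms, and its $0$-forms are pure. The indecomposables are described as follows; for $p=2$ see Hunter [10].

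**Proposition 3.** *The module $\mathrm{Ind}\,H^*X_0$ has an increasing filtration by Steenrod submodules, finite in each degree, with quotients $N(r,0)/D^p$ for $r\ge1$. Here $D^p$ is the set of $p$-th powers in $D$.*

*Proof.* The algebra $H$ is graded by weight, and both $V$ and the Steenrod operations preserve weight. The reduced diagonal of a generator has larger total weight than the generator. So the lowest weight term of a primitive is primitive for the diagonal in which all the generators are primitive. That term therefore lies in $R^+$, the positive degree part of $\bigoplus_rR(r,0)$, and it is killed by $V$.

By [19], the image of $\mathrm{Prim}\,H$ in $\mathrm{Ind}\,H$ is the kernel of $V$. Hence the dimension of $\mathrm{Prim}\,H$ in degree $d$ is the number of generators of degree $d$ killed by $V$, plus its dimension in degree $d/p$ if $2p\mid d$. The admissible basis shows that $R^+\cap\ker V$ obeys the same recursion. So the lowest weight terms span $R^+\cap\ker V$, whose dual is $\bigoplus_rN(r,0)/D^p$. ∎

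The next statement is close to results of Kashiwabara [13]. We include a proof.

**Proposition 4.** *Every pure class lifts to $MU^*X_0$.*

*Proof.* The space $B\Sigma_k$ is a stable retract of $X_0$, and has the same cohomology in a given degree when $k$ is large. By transfer, it suffices to lift the restriction of the class to a Sylow subgroup of $\Sigma_k$. Such a group $G$ is built from the trivial group by products and wreath products with $\mathbf Z/p$.

Let $\tilde I\subset H_*(\coprod B\Sigma_k)$ be the ideal generated by the words containing a Bockstein. It is closed under the Dyer-Lashof operations and contains all odd classes. We show inductively that $H_*BG$ has a basis in which every element either maps into $\tilde I$ or is *good*, meaning that it has even degree and its dual lifts to $MU^*BG$. This suffices, since a pure class then restricts to a combination of duals of good elements.

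Products are clear. For $\mathbf Z/p\wr G$ take the usual basis, consisting of the classes $\epsilon_i\otimes x^{\otimes p}$, where $\epsilon_i$ generates $H_iB\mathbf Z/p$, and of the nonconstant $p$-fold tensors of basis elements up to rotation.

If $x$ is good, the dual of $\epsilon_{2i}\otimes x^{\otimes p}$ is the external Steenrod power of $x^*$ times a power of an Euler class. It lifts by the power operation in $MU$. The dual of a nonconstant tensor of good elements is a transfer, and also lifts. All other basis elements map into $\tilde I$. ∎

Recall that $X_0\simeq J\times\mathrm{Cok}$. Here $J$ is the fibre of $\psi^l-1:BU\to BU$ for a generator $l$ of $(\mathbf Z/p^2)^\times$, and $\mathrm{Cok}$ is acyclic for periodic $K$-theory (see [18] and [9]). Let $\partial:H_{d+1}(-;\mathbf F_p)\to H_d(-;\mathbf Z)$ be the integral Bockstein.

**Corollary 1.** *Spherical classes of positive degree in $H$ lie in $I$. If $\alpha\in\pi_d\mathrm{Cok}$ and $h_{\mathbf Z}(\alpha)=\partial\eta$ with $\eta\in H$, then $\eta\in I$.*

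*Proof.* A pure class $v$ of positive degree is the reduction of an integral torsion class, so it vanishes on spheres.

Suppose that $|v|=d+1$. Then $v$ lifts to $\widetilde{ku}{}^{d+1}(X_0)\simeq\widetilde{ku}{}^d(X_0;\mathbf Q/\mathbf Z)$. The restriction of this lift along $\alpha$ is $\pm\langle v,\eta\rangle/p\in\mathbf Q/\mathbf Z$. This number can be computed in periodic $K$-theory, where the lift vanishes on $\mathrm{Cok}$. ∎

## 4. Transpotence and the loop space of $Q_0S^0$.

Let $Y$ be a simply connected infinite loop space of finite type. Recall that $C_*\Omega Y$ has a minimal Adams-Hilton model (see [7] for instance). This is the tensor algebra on the desuspension of $\tilde H_*Y$. Its differential has no linear part, and its quadratic part is the reduced diagonal. The linear part of a cycle is its homology suspension.

**Definition:** Let $v\in H^{2n}Y$ satisfy $v^p=0$, and let $z\in H_{2np-2}\Omega Y$ satisfy $\sigma z=0$. The *transpotence* $t_v(z)$ is the value of $v\otimes v^{p-1}$ on the quadratic part of a cycle representing $z$.

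It is well defined because $v^p=0$. It vanishes on decomposables because $v^{p-1}$ vanishes on primitives.

**Proposition 5.** *With signs depending only on $n$ and $p$, the following hold.*

i) *Let $f:S^{2np-1}\to Y$ satisfy $h(f)=0$, and let $f'$ be its adjoint. In the cone of $f$ we have $v^p=\pm t_v(h(f'))\,\tau$, where $\tau$ is the class of the new cell.*

ii) *For $x\in H_{2n-1}\Omega Y$ we have $t_v(\beta Q^nx)=\pm\langle v,\sigma x\rangle$.*

*Proof.* A model for the cone is obtained by adjoining a generator whose differential represents $h(f')$. This model is minimal, since $h(f)=0$. This proves i).

By Kochman's theorem [14], $-\beta Q^nx$ is the symmetric $p$-fold Massey product of $x$. Thus, up to signs, it is represented by $\sum_{0<l<p}g_lg_{p-l}$, where $g_1$ represents $x$ and $dg_i=\sum_{0<l<i}g_lg_{i-l}$ for $i<p$. Such a defining system can be carried to the minimal model. The linear parts $\bar g_i$ then have reduced diagonal $\pm\sum_l\bar g_l\otimes\bar g_{i-l}$, so that $\langle v^i,\bar g_i\rangle=\pm\langle v,\sigma x\rangle^i$. Hence $t_v(\beta Q^nx)=\pm\langle v,\sigma x\rangle^p=\pm\langle v,\sigma x\rangle$. ∎

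The space $X_0$ is simply connected, since $p$ is odd. We now take $Y=X_0$.

**Proposition 6.**

i) *Every primitive in $I$ is the suspension of a class in $H_*X_{-1}$.*

ii) *A class of odd degree in $H_*X_{-1}$ with zero suspension is decomposable.*

iii) *A primitive $z\in H_{2np-2}X_{-1}$ with $\sigma z=0$ has the form $\beta Q^nx$, with $x$ primitive and $\sigma x\in I$.*

iv) *If $z\in H_*X_{-1}$, $\sigma z=0$, and $t_v(z)\ne0$ for some $v$, then $z^p\ne0$.*

*Proof.* We use the standard description of the Eilenberg-Moore spectral sequence of an $H$-space (see [4] and [12]). It is a spectral sequence of Hopf algebras converging to $H^*X_{-1}$. Its $E_2$ term is the tensor product of:

- a divided power algebra on $su$ for each odd generator $u$;
- an exterior algebra on $sv$ for each even generator $v$;
- a divided power algebra on $t_{v_k}$ for each truncated generator $v_k$.

The first possible differential is $d_{p-1}$. Up to a unit it is determined by $d_{p-1}\gamma_p(su)=s\beta P^lu$, where $|u|=2l+1$. Moreover, the kernel $K$ of the cohomology suspension on $\mathrm{Ind}\,H^*X_0$ lies in degrees congruent to $2$ modulo $2p$.

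We claim that $K$ is spanned by the classes $\beta P^lu$ with $|u|=2l+1$. Since $K$ is a Steenrod submodule, the operations $q_j$ ($j\ge0$) and $e_j$ ($j\ge1$) vanish on it for degree reasons. Let $F\in N(r,0)$ represent the leading term of an element of $K$ in the filtration of Proposition 3. All contractions $q_jF$ vanish, so $F\in D$. Also $e_jF=-f_j^p$ with $f_j\in D$, for $1\le j\le r$.

By (2), the element $F-\sum_ja_jf_j^p$ is killed by $e_1,\dots,e_r$, and so by the Euler field $e_0$. Its grade is $1$ modulo $p$, so it is zero. Thus $c_0F=\sum_{j=1}^rc_jf_j^p$. Modulo $c_0$, the elements $c_1,\dots,c_{r-1}$ and $c_r=1$ are independent over the $p$-th powers. Hence $c_0$ divides every $f_j$.

The $1$-form $\omega=\sum_j(f_j/c_0)\,dc_{j-1}$ therefore lies in $N(r,0)$. Let $2l+1$ be its degree. The operation $P^l$ raises its coefficients in the $dy_s$ to the $p$-th power, so
$$q_jP^l\omega=(q_{j-1}\omega)^p=-f_j^p\quad(1\le j\le r),\qquad \beta P^l\omega=-\sum_ja_jq_jP^l\omega=F.$$
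We lift $\omega$ to an indecomposable $u$, subtract $\beta P^lu\in K$, and induct on the filtration. This proves the claim.

It follows that $E_p=E_\infty$. Indeed, $E_p$ is obtained from $E_2$ by truncating some of the first factors at height $p$ and deleting the corresponding exterior factors. A later differential would, in its lowest degree, take an even generator to an odd primitive $sv$. This would be an element of $K$ not accounted for by $d_{p-1}$.

Dually, the associated graded algebra of $H_*X_{-1}$ is the tensor product of two algebras. The first is generated by classes of filtration one, which are detected by $\sigma$. The second is polynomial on the even classes of filtration two dual to the $t_{v_k}$. This gives ii) and iv). It also shows that a class killed by $\sigma$ and by all the $t_{v_k}$ is decomposable.

In the claim we may take $u$ primitive. Then $\beta P^lu$ is pure if $u$ is a $1$-form, and is zero if $u$ is a form of higher degree. So the primitives in $I$ annihilate $K$, which is i).

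Finally, the $v_k$ are independent modulo decomposables and pure classes. Given $z$ as in iii), there is therefore a primitive $w\in I$ with $\langle v_k,w\rangle=t_{v_k}(z)$ for all $v_k$ of degree $2n$. By i), $w=\sigma x$, and we may take $x$ primitive since its degree is odd. By Proposition 5, $z\mp\beta Q^nx$ is a decomposable primitive. Its degree is not divisible by $2p$, so it is zero. ∎

## 5. Spherical classes in homology mod $p$.

Recall from [17] that $\alpha_1\in\pi^s_{2p-3}$ is, up to a unit, the only element of positive degree detected by a primary operation. Recall also that the 2-line of the Adams spectral sequence in stem $2(p-1)p^{j+1}-2$ is spanned by a nonzero class $b_j$. Over $\mathcal P$ this class is the pullback of $b_0$ along $\phi^j$. An element has *Kervaire invariant one* if it is detected by a nonzero multiple of some $b_j$.

For $\alpha\in\pi_d^s$ let $f_m:S^{d+m}\to X_m$ denote its adjoints, so that $\sigma h(f_m)=\pm h(f_{m+1})$.

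**Theorem 2.** *Let $\alpha\in\pi_d^s$ with $d>0$. Then $h(f_0)\ne0$ if and only if $\alpha$ is a nonzero multiple of $\alpha_1$ or has Kervaire invariant one. For $m\ge1$ we have $h(f_m)=0$ unless $m=1$ and $d=2p-3$.*

*Proof.* Suppose that $h(f_0)\ne0$. Since $H_{d+m}X_m=0$ for large $m$, there is a last $m\ge0$ with $z=h(f_m)\ne0$. This class is primitive, and is killed by $\sigma$ and by all Steenrod operations of positive degree.

*The class $z$ is indecomposable.* Otherwise $z=w^p$, with $w$ primitive of degree $2n$. If $m=0$, then $w\in I$ by Corollary 1, since $H/I$ is polynomial. For every $m$ we can thus write $w=\sigma x$ with $x$ an odd primitive in $H_*X_{m-1}$, by 2) or Proposition 6.

The odd primitives $h(f_{m-1})$ and $\pm Q^nx$ have the same suspension, so they are equal. Hence $\beta Q^nx=0$. For $m\ge1$ this contradicts 2). For $m=0$ it contradicts Proposition 5, since a nonzero element of $I$ pairs nontrivially with some $v$ satisfying $v^p=0$.

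By 2), we now have $z=\beta Q^nx$ with $x\ne0$ primitive of degree $2n-1$. There is no decomposable correction, since it would be primitive of degree $2np-2$.

*The class $w=\sigma x$ is full.* Formula (1) gives $(\beta x)^p=0$, and so $\beta x=0$. Let $Y$ be the simply connected cover of $X_{m+1}$. Its homology is that of $X_{m+1}$, with the generator $x_1$ omitted when $m=0$. It is primitively generated, so all $p$-th powers in $\tilde H^*Y$ vanish.

Let $C$ be the cone of $f_{m+1}:S^{2np-1}\to Y$. By Proposition 5 we can choose the sign of $\tau$ so that
$$v^p=\langle v,w\rangle\,\tau\quad\text{in }H^*C,\qquad\text{for all }v\in H^{2n}Y.\tag{4}$$
If $v=P^iv_0$ with $i>0$, then $v^p=P^{pi}(v_0^p)=0$ in $H^*C$. So $w$ is annihilated by the reduced powers. So is $x$, since $\sigma$ is injective on odd primitives. Proposition 1 now shows that $w$ is full.

*The cone gives an extension.* Since $w$ is primitive, the formula
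$$v\mapsto\sum_{i<p}\langle v,w^i\rangle\,T^i/i!$$
defines a ring map $H^*Y\to\mathbf F_p[T]/(T^p)$, where $|T|=2n$. By Borel's theorem, $H^*Y$ is a tensor product of exterior algebras and of algebras truncated at height $p$. So $H^*C$ is presented by the same generators together with $\tau$, which annihilates all classes of positive degree. The truncation relations of the generators of degree $2n$ are replaced by (4). Our map therefore lifts to a graded ring map $H^*C\to\mathbf F_p[T]/(T^{p+1})$ sending $\tau$ to $T^p$.

The coefficient of $T^p$ is a class $\theta\in H_{2np}C$ with reduced diagonal
$$\sum_{0<i<p}\frac{w^i}{i!}\otimes\frac{w^{p-i}}{(p-i)!}.$$
The reduced powers annihilate this sum, so $P^i_*\theta$ is primitive for $i>0$. By (4), $P^n_*\theta=w$. Thus $\mathrm{Prim}\,H_*Y\oplus\mathbf F_p\theta$ is a $\mathcal P$-module, and its dual is an extension of $(\mathrm{Prim}\,H_*Y)^*$ by $\tau$.

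Suppose that $w$ has a nonzero component of length $r\ge1$. This component is full and of even degree, so $m+1=r+2\delta$ for an integer $\delta$. Restrict the extension to the summand $M_\delta$ of $r$-forms. Degree $2n$ corresponds there to grade $n-\delta$. We obtain an extension of type $(n,\delta)$ whose functional is the given component of $w$. By Theorem 1,
$$r=1,\qquad m=0,\qquad n=(p-1)p^j,\qquad d=2(p-1)p^{j+1}-2.$$

Otherwise $w$ is a multiple of $x_{m+1}$, and $m+1=2n$. Applying (4) to the fundamental class, which is stable, we see that $P^n$ detects $\alpha$. Then $n=1$, $m=1$ and $d=2p-3$. Conversely, $\alpha_1$ generates the first nonzero homotopy group of $X_0$, so its Hurewicz image is nonzero.

*The Kervaire stems.* Let $n=(p-1)p^j$ and $d=2np-2$, and let $\alpha\in\pi_d^s$ be arbitrary. We have shown that $h(f_1)=0$ and $h(f_0)=\beta Q^nx$, where $w=\sigma x$ is a multiple of $\beta Q^{p^j}x_1$. This multiple is zero exactly when $h(f_0)$ is.

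The stable summand of weight $p$ in $X_1$ is $\Sigma B\Sigma_p$. Projecting $f_1$ to it gives $\gamma\in\pi_d^s(B\Sigma_p)$. Let $\lambda:B\Sigma_p\to S^0$ be the stable transfer. By the Kahn-Priddy theorem [11] and the delooping of the James-Hopf map [15], the map $\alpha\mapsto\lambda\gamma$ is induced by a self-equivalence of $X_0$. It is therefore bijective and preserves the kernel of $h$. So it suffices to prove that $\lambda\gamma$ has Kervaire invariant one exactly when $w\ne0$.

We have $H^dB\Sigma_p=0$. The odd cohomology of the cone of $\gamma$ is an extension $L$ of type $(n,0)$, with $r=1$ and with functional $w$ up to a unit. If $w=0$, then $L$ splits by the example in Section 2. No Bockstein can hit the new cell, so the cohomology of the cone splits over the Steenrod algebra. Thus $\gamma$ has Adams filtration at least two, and $\lambda\gamma$ at least three.

Suppose that $w\ne0$. The cone of $\lambda$ is a stunted lens spectrum, and realizes the extension $M_0\subset M_0+\mathbf F_p\,d\log y$. Over $\mathcal P$, the class of $\lambda\gamma$ on the 2-line is the splice of this extension with $L$.

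For $j=0$ the splice is nonzero. Otherwise $L$ would extend to a module in which $P^{p-1}P^1d\log y\ne0$, whereas $P^{p-1}P^1=0$. So the splice is a nonzero multiple of $b_0$. For general $j$, Proposition 2 and the identity $\mathcal C\,d\log y=d\log y$ show that the splice is the pullback along $\phi^j$ of such a class. It is therefore a nonzero multiple of $b_j$. ∎

## 6. Spherical classes in integral homology.

An element with $h(\alpha)=0$ may still have $h_{\mathbf Z}(\alpha)\ne0$, since $H_*(X_0;\mathbf Z)$ contains torsion of every order $p^j$. We control this through $p$-th powers in the cone.

**Proposition 7.** *Let $f_0:S^{2np-1}\to X_0$ satisfy $h(f_0)=0$. If $v\in H^{2n}X_0$ satisfies $\beta v=0$ and $v^p=0$, then $v^p=0$ in the cone of $f_0$.*

*Proof.* By Proposition 6, $h(f_{-1})=\beta Q^nx$ with $w=\sigma x\in I$. By Proposition 5, any $v$ of degree $2n$ with $v^p=0$ in $X_0$ satisfies $v^p=\pm\langle v,w\rangle\tau$ in the cone. So it suffices to prove that $w\in\beta H$.

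We first show that $\beta w=0$. This class is an odd primitive, so it is enough to pair it with primitive cohomology classes $u$ of degree $2n-1$. If $u$ is a $1$-form, then $\beta u$ is pure and $\langle\beta u,w\rangle=0$. If $u$ is a $k$-form with $k\ge3$, then $P^{n-1}u=0$, and this persists in the cone for degree reasons. The Adem relation and instability give, in the cone,
$$(\beta u)^p=P^n\beta u=P^1\beta P^{n-1}u-(n-1)\beta P^nu=0.$$
So again $\langle\beta u,w\rangle=0$.

The admissible basis shows that $\mathrm{Ind}\,H$ is acyclic for $\beta$. Hence $w=\beta w'+(w'')^p$ with $w'$ and $w''$ primitive. Both lie in $I$. Suppose that $w''\ne0$, so that $p\mid n$. By Proposition 6 we can write $w'=\sigma x'$ and $w''=\sigma x''$, and modulo decomposables
$$x\equiv\pm\beta x'\pm Q^{n/p}x'',\qquad\beta x\equiv\pm\beta Q^{n/p}x''.$$
So $\sigma\beta x=0$, and by Proposition 5 some transpotence is nonzero on $\beta x$. By Proposition 6, $(\beta x)^p\ne0$. But (1) gives $(\beta x)^p=\pm P^1_*h(f_{-1})=0$, a contradiction. ∎

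Recall the homology Bockstein spectral sequence $(E^j,\beta_{(j)})$ of $X_0$, with $E^1=H$ (see part I, Section 4 of [5]). For $j\ge1$, the algebra $E^{j+1}$ is free commutative on the classes
$$g^{p^j}\qquad\text{and}\qquad\beta_{(j+1)}g^{p^j}=g^{p^j-1}\beta g.\tag{5}$$
Here $g$ runs over the even generators whose first letter has no Bockstein. The formula for the differential holds for every even class $g$.

**Proposition 8.** *If $\alpha\in\pi_d\mathrm{Cok}$ and $h(\alpha)=0$, then $h_{\mathbf Z}(\alpha)=0$.*

*Proof.* Suppose not. Replacing $\alpha$ by a multiple, we may assume that $h_{\mathbf Z}(\alpha)$ has order $p$. Write $h_{\mathbf Z}(\alpha)=p^j\zeta$ in $H_d(X_0;\mathbf Z)$ with $j\ge1$ maximal.

By maximality, $\zeta$ is nonzero in $E^{j+1}$. It is primitive there, because $p^j$ kills its reduced diagonal. Since $\zeta$ has order $p^{j+1}$, there is $\eta\in H$ with $\beta_{(j+1)}\eta=\zeta$ and $\partial\eta=p^j\zeta$. By Corollary 1, $\eta\in I$.

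Being a boundary, $\zeta$ lies in the ideal of the odd generators in (5), and so is not a $p$-th power. It is therefore indecomposable. Modulo decomposables in $E^{j+1}$ we have $\zeta\equiv\beta_{(j+1)}y^{p^j}$ and $\eta\equiv y^{p^j}$, where $y$ is a nonzero combination of the generators $g$.

Pure classes are integral by Proposition 4, so the projection $H\to B$ induces ring maps $E^{i+1}\to B^{p^i}$ for all $i$. Since $\eta\in I$, the combination $y$ involves only generators lying in $I$. Then $Vy=0$, and we may alter $y$ by decomposables to make it primitive. Put $x=y^{p^{j-1}}$. An odd primitive is determined by its indecomposable part, so
$$\zeta=\beta_{(j+1)}x^p=x^{p-1}\beta_{(j)}x\qquad\text{in }E^{j+1}.$$

Choose a functional $u$ on $\mathrm{Ind}\,E^j$ which takes the value $1$ on $\beta_{(j)}x$ and vanishes on $\beta_{(j)}g^{p^{j-1}}$ for all generators $g\in B$. In the cohomology Bockstein spectral sequence put $v=\beta_{(j)}u$. Then $\langle v,x\rangle=\pm1$, and $v$ vanishes on $B^{p^{j-1}}$.

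Represent $v$ by the reduction of an integral class. The pure part of this representative is integral and pairs trivially with $E^j$, so we may subtract it. Thus $v$ has a representative with $\beta v=0$ and $v^p=0$. By Proposition 7,
$$\beta_{(j)}(uv^{p-1})=v^p=0$$
in the Bockstein spectral sequence of the cone of $\alpha$.

On the other hand, the new cell has boundary $p^j\zeta$. So $\tau$ is nonzero on the $j$-th page, and $\beta_{(j)}(uv^{p-1})=\pm\langle uv^{p-1},\zeta\rangle\tau$ there. Since $x$ and $\beta_{(j)}x$ are primitive,
$$\langle uv^{p-1},\zeta\rangle=\langle uv^{p-1},x^{p-1}\beta_{(j)}x\rangle=\pm(p-1)!\ne0.$$
This is a contradiction. ∎

**Theorem 3.** *Let $p$ be an odd prime and $d>0$. The $p$-primary part of the image of $\pi_d^s\to H_d(Q_0S^0;\mathbf Z)$ has order $p$ in the following cases, and is zero in all others:*

i) *$d=2p-3$, where it is generated by the image of $\alpha_1$;*

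ii) *$d=2(p-1)p^{j+1}-2$ and an element of Kervaire invariant one exists in this stem, where it is generated by the image of any such element;*

iii) *$p=3$ and $d=11$, where it is generated by the image of a generator of $\pi_{11}J=\mathbf Z/9$.*

*In particular, for $p\ge5$ it is nonzero only for $d=2p-3$ and $d=2p^2-2p-2$.*

*Proof.* The image is the direct sum of the images for $J$ and for $\mathrm{Cok}$. On $\pi_*\mathrm{Cok}$ the maps $h$ and $h_{\mathbf Z}$ have the same kernel by Proposition 8. By Theorem 2, this factor contributes exactly ii).

The group $\pi_dJ$ vanishes unless $d=2i-1$ with $i=(p-1)k$, and then it is a quotient of $\pi_dU$. By Bott's theorem [2], its Hurewicz image consists of multiples of $(i-1)!$. Let $j$ be least with $k<p^j$. By (5), $E^{j+1}$ vanishes in degree $d$, so $p^j$ kills $H_d(X_0;\mathbf Z)$. The image is therefore zero if $p^j$ divides $(i-1)!$.

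For $j=1$ this divisibility holds unless $k=1$, which is case i). For $j\ge2$ the $p$-adic valuation of $(i-1)!$ is at least $(p-1)p^{j-2}-1$. This is at least $j$ unless $p=3$ and $j=2$. In that case $9$ divides $(2k-1)!$ for $k\ge4$. There remains $p=k=3$, where $d=11$ and the image has order at most $3$.

Take $l=2$ in the definition of $J$, and let $\alpha$ generate $\pi_{11}J$. The map $J\to BU$ extends over the cone of $\alpha$ to a class $\xi$ such that $(\psi^2-1)\xi$ comes from a generator of $\pi_{12}BU$. Rationally the cone is $S^{12}$. Up to 3-local units, $\mathrm{ch}_6\xi$ takes the value $1/63$ on it, and so the sixth Chern class of $\xi$ takes the value $5!/63$. If $h_{\mathbf Z}(\alpha)$ were zero, the new cell would give an integral homology class, and $5!/63=40/21$ would be a 3-local integer. This proves iii).

The last statement follows from Ravenel's theorem [22] that, for $p\ge5$, the class $b_j$ survives only when $j=0$, where it detects $\beta_1$. ∎

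**Remark:** According to the preprint [8], the class $b_j$ survives at $p=3$ exactly for $j=0,2,3$. Granting this, the 3-primary image is nonzero exactly for $d=3,10,11,106,322$.

In the language of covering manifolds used in [1], the theorem says that coverings of homology spheres have almost no odd-primary characteristic numbers.

**Corollary 2.** *Let $M$ be an integral homology $d$-sphere, and let $f:M\to B\Sigma_k$ classify a finite covering. If $p$ is odd and $(p,d)$ is not listed in Theorem 3, then $f_*[M]\in H_d(\Sigma_k;\mathbf Z)$ has order prime to $p$.*

*Proof.* This is clear for $d=1$. For $d\ge2$, the composite $M\to B\Sigma_k\to Q_0S^0$ factors through the plus construction $M^+\simeq S^d$, and $B\Sigma_k\to Q_0S^0$ is injective in integral homology. ∎
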